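\documentclass[11pt]{amsart}
\usepackage{amsthm,amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\N}{\mathcal N}
\newcommand{\hh}[1]{\langle #1\rangle}
\allowdisplaybreaks

\begin{document}
\title{The Second Main Theorem for every smooth plane curve of large degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a Second Main Theorem with truncation level one for every smooth curve of degree at least $30$ in the projective plane, with no genericity assumption. It holds for entire curves, and for maps from a disc with an error term that is linear in the growth index.
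\end{abstract}
\maketitle

\section{Introduction}

Nevanlinna's Second Main Theorem \cite{Ne} was extended by Cartan \cite{Ca} to hyperplanes in $\PP^n$. Ru \cite{Ru} later proved the defect relation $\sum\delta_f(D_j)\le n+1$ for hypersurfaces in general position. These results need many targets and say nothing about a single irreducible one. For a smooth curve $D\subset\PP^2$ of degree $d$, the conjecture of Griffiths \cite{Gr}, in its truncated form, predicts that
\[(d-3-\epsilon)T_f(r)\le N^{(1)}_f(r,D)\]
outside a small set of radii, for every Zariski dense $f:\C\to\PP^2$. Here $T_f$ is the characteristic function for the Fubini--Study form, and $N_f^{(1)}$ counts the points of $f^{-1}(D)$ without multiplicity. Any positive constant in place of $d-3$ forces the entire curves in $\PP^2\setminus D$ to be algebraically degenerate. The Green--Griffiths--Lang conjecture asserts more precisely that, for $d\ge4$, they all lie in one algebraic curve.

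Much is known when $D$ is \emph{generic}. The hyperbolicity of $\PP^2\setminus D$ was proved by Siu--Yeung \cite{SY}, and the degree was lowered in \cite{EG,Ro,HHMX,CHLX}. An inequality $T_f\le C_dN^{(1)}_f+o(T_f)$ for generic $D$ is due to Huynh--Vu--Xie \cite{HVX} in large degree (see also \cite{BD}), and to Hou--Huynh--Merker--Xie \cite{HHMX} for $d\ge12$. These proofs leave out a subset of the parameter space. Contreras--Cummings--Riedl--Torres \cite{CCRT} recently gave a test for the Green--Griffiths--Lang conjecture which applies to an individual curve. They verified it for several families, and found others for which it is inconclusive. In this paper we treat \emph{every} smooth curve of degree $d\ge30$.

We work in the setting of Ru and Sibony \cite{RS}, where the source is the disc $\Delta(R)$ of radius $0<R\le\infty$.

\begin{definition}[\cite{RS}]
The {\bf growth index} of a non-constant holomorphic map $f:\Delta(R)\to\PP^2$ is
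\[c_f=\inf\Big\{c>0~\Big|~\int_0^R\exp(cT_f(r))\,dr=\infty\Big\}.\]
\end{definition}

Thus $c_f=0$ when $R=\infty$. Ru and Sibony showed that the theorems of Nevanlinna and Cartan hold on discs, with an additional term proportional to $c_f$. Our main result has the same form.

\begin{theorem}[The Second Main Theorem]\label{main}
Let $D\subset\PP^2$ be any smooth curve of degree $d\ge30$. There are an algebraic curve $Z\supset D$ and a constant $C>0$, depending only on $D$, with the following property. If $f:\Delta(R)\to\PP^2$, $0<R\le\infty$, is a non-constant holomorphic map with $c_f<\infty$ whose image is not contained in $Z$, then
\[\limsup_{r\to R}\frac{N^{(1)}_f(r,D)}{T_f(r)}\ \ge\ \frac{d-29}{30}-C\,c_f.\]
\end{theorem}

\noindent{\bf Remarks}. (a) For $R=\infty$, the defect of $D$, even with multiplicities ignored, is at most $1-\frac{d-29}{30d}$.

(b) The coefficient has the expected order of growth in $d$, but it is not the conjectured $d-3$. The one obtained in \cite{HHMX} for generic curves is about $0.093\,d$. Our proof gives no bound for $C$ or for the degree of $Z$.

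\begin{corollary}\label{ggl}
Let $D$ and $Z$ be as above. There is $c_0>0$ such that the following hold.

(a) Every non-constant holomorphic map $\C\to\PP^2\setminus D$ has its image in $Z$. So the Green--Griffiths--Lang conjecture holds for $\PP^2\setminus D$.

(b) Every holomorphic map $f:\Delta(1)\to\PP^2\setminus D$ whose image is not contained in $Z$ satisfies
\[\limsup_{r\to1}\frac{T_f(r)}{\log\frac1{1-r}}\le\frac1{c_0}.\]

(c) If $\Gamma\not\subset Z$ is an irreducible curve, with normalization $\nu:\tilde\Gamma\to\Gamma$ of genus $g$, then $c_0\deg\Gamma\le2g-2+\#\nu^{-1}(D)$.
\end{corollary}

On a compact manifold, a bound as in (b) for all discs characterizes Kobayashi hyperbolicity \cite[Theorem 2.1]{RS}.

The proof starts from the method of Demailly--El Goul \cite{DE,EG}. One looks for two independent differential equations of order two satisfied by $f$, and then applies McQuillan's theory of foliated surfaces \cite{McQ}. We show that the second equation can be missing in only one case: $D$ and $f$ are geodesics of a meromorphic connection with few poles, of the kind considered by Nadel \cite{Na}. This case does occur, and it is usually removed by a genericity assumption.

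We treat it in two steps. First, the smoothness of $D$ forces the connection to be \emph{flat}, so that the derivative of $f$ is tangent to a Riccati foliation on a threefold (Proposition \ref{flat}). Second, we extend the McQuillan--Brunella inequality for the normal bundle to such foliations, with no assumption on their singularities (Theorem \ref{ric}). The second step uses the classification of flat connections of rank two by Corlette--Simpson \cite{CS} and Loray--Pereira--Touzet \cite{LPT}.

Throughout the paper, $D=\{F=0\}$ and
\[\kappa=d-3,\qquad\delta=\frac{d-29}{30}.\]
We use $dd^c=\frac{\sqrt{-1}}{2\pi}\partial\bar\partial$, and we write line bundles additively.

\section{Examples and applications}

For $R=1$ we have
\begin{equation}\label{index}
c_f=\liminf_{r\to1}\frac{\log\frac1{1-r}}{T_f(r)}.
\end{equation}
Indeed, if $c'T_f(r)\le\log\frac1{1-r}$ near $1$, then $\int^1e^{cT_f}dr<\infty$ for $c<c'$. If the opposite inequality holds at radii $r_n\to1$, then $\int_{r_n}^1e^{cT_f}dr\ge(1-r_n)^{1-c/c'}\to\infty$ for $c>c'$. Parts (a) and (b) of Corollary \ref{ggl} therefore follow from Theorem \ref{main}, with $c_0=\delta/C$.

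\medskip
\noindent{\bf Example 1}. Let $\Gamma$ be as in Corollary \ref{ggl}(c), and put $\chi=2g-2+\#\nu^{-1}(D)$. By (a), the surface $\tilde\Gamma\setminus\nu^{-1}(D)$ is hyperbolic. Its universal covering gives a map $f:\Delta(1)\to\PP^2\setminus D$. Large hyperbolic discs become equidistributed in a hyperbolic surface of finite area \cite{EM}, so
\[T_f(r)\sim\frac{\deg\Gamma}{\chi}\log\frac1{1-r}.\]
Hence (b) implies (c).

\medskip
\noindent{\bf Example 2}. Let $X\subset\PP^3$ be any smooth surface of the form $x_3^d=F(x_0,x_1,x_2)$ with $d\ge60$. If $f$ is the projection to $\PP^2$ of a map $\Delta(R)\to X$, the zeros of $F\circ f$ have multiplicity at least $d$. So $N_f^{(1)}(r,D)\le T_f(r)+O(1)$. Since $\delta>1$, the growth index is bounded below by a positive constant, unless the image of $f$ lies in $Z$. In particular, all the entire curves of $X$ lie in one algebraic curve.

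\medskip
\noindent{\bf Example 3}. Let $J$ be the Legendre polynomial of degree $d$. The curve $y^d=J(x)$ is smooth in $\PP^2$, and it is a solution of
\[(1-x^2)\big(yy''+(d-1)y'^2\big)-2xyy'+(d+1)y^2=0.\]
The degree of this equation does not grow with $d$. The other solutions are $y^d=aJ(x)+bJ_2(x)$, where $J_2$ is the Legendre function of the second kind. They are transcendental for $b\ne0$. The Fermat curve satisfies a similar equation, with algebraic solutions. Equations of this kind are the reason for Section \ref{secric}.

\section{The Logarithmic Derivative Lemma and Nevanlinna currents}

\noindent{\bf A. Normalized limits}.
Let $f$ be non-constant with $c:=c_f<\infty$, and write $T=T_f$. After rescaling, $R=1$ or $R=\infty$. If $R=\infty$ and $f$ is rational, we replace $f$ by $f\circ\exp$, which does not increase the left side in Theorem \ref{main}. Put $s=\log\frac1{1-r}$ if $R=1$, and $s=\log r$ if $R=\infty$. In both cases $T\to\infty$ and $\liminf s/T=c$.

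We use $s$ as the variable. Choose $s_n\to\infty$ along which $s/T\to c$. Call a set \emph{negligible} if it meets $[s_n,2s_n]$ in a set of outer measure $o(s_n)$. Fix an ultrafilter containing the complements of all negligible sets. For a function $u(r)$ put
\[[u]=\lim u(r)/T(r),\]
the limit being taken along this ultrafilter. Then $[s]\le2c$. It suffices to prove that $\bar n:=[N^{(1)}_f(r,D)]$ is at least $\delta-Cc$.

For a map $h$ from $\Delta(R)$ to a projective variety $V$ and a line bundle $L$ on $V$, we write $\hh L=[T_{h,L}]$. The letter $A$ denotes an ample bundle, and we only consider maps with $\hh A<\infty$. We use the same notation for maps defined on a finite ramified covering $Y\to\Delta(R)$. All quantities are then averaged over the sheets, and derivatives are taken with respect to the coordinate $z$ of $\Delta(R)$.

\medskip
\noindent{\bf Convention}. A statement holds for \emph{general} $h$ if it holds whenever the image of $h$ is not contained in a certain proper algebraic subset. This subset and the constants $C$ may depend on the algebraic data and on $\epsilon$. They never depend on $f$, on $h$, or on the ultrafilter.

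\medskip
By the First Main Theorem, $\hh E\ge0$ for an effective divisor $E$ and general $h$. Consequently, if we compose a general $h$ with a rational map, or lift it through a generically finite map, then $\hh A$ is multiplied by at most a constant. Let $m(r,u)$ be the mean of $\log^+|u|$ on the circle of radius $r$. If $\zeta\not\equiv0$ is a meromorphic section of $h^*(-L)$, the Green--Jensen formula gives
\begin{equation}\label{jensen}
\hh L\le[m(r,\|\zeta\|)]+[N_\zeta(r,\infty)].
\end{equation}

\medskip
\noindent{\bf B. Three lemmas}.

\begin{lemma}[Logarithmic Derivative Lemma]\label{ldl}
(a) Let $u\not\equiv0$ be meromorphic on $\Delta(R)$, with $[T_u]<\infty$. Then $[m(r,u'/u)]\le Cc$ and $[m(r,u''/u)]\le Cc$. The first estimate also holds on $Y$.

(b) Let $B$ be a simple normal crossing divisor on a smooth $V$, not containing the image of $h:Y\to V$. Then $[m(r,\|h'\|)]\le Cc$, where the norm is taken in $T_V(-\log B)$.
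\end{lemma}

\begin{proof}
For $R=\infty$, (a) is classical. For $R=1$, apply \cite[Theorems 5.1 and 5.2]{RS} with $\gamma(r)=1/(1-r)$. The bound there is $Cs+O(\log T_u+\log s)$, outside a set of finite measure for $ds$. The proof of the first estimate uses only the First Main Theorem and the Calculus Lemma, so it applies on $Y$ after averaging over the sheets.

For (b), cover $V$ by finitely many open sets, each relatively compact in a Zariski open set on which $\Omega^1_V(\log B)$ has a basis $du_i/u_i$, with $u_i$ rational. Then apply (a) to the functions $u_i\circ h$.
\end{proof}

For a point $a\in V$, let $N_h(r,a)$ be the counting function of $h^*\mathfrak m_a$, and let $m_h(r,a)=m(r,1/\mathrm{dist}(h,a))$.

\begin{lemma}\label{dir}
Let $V$ be irreducible, and let $\Sigma\subset V$ be an analytic germ at $a$ with $\dim\Sigma<\dim V$. Let $\epsilon>0$. If $h$ is general and all its branches through $a$ lie in $\Sigma$, then $[N_h(r,a)]\le\epsilon\hh A$.
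\end{lemma}

\begin{proof}
Let $n=\dim V$. The dimension of $H^0(V,mA)$ grows like $m^n$, and that of $\OO_\Sigma/\mathfrak m_a^k$ is $O(k^{n-1})$. So for large $m$ there is a non-zero section $\sigma$ of $mA$ whose restriction to $\Sigma$ lies in $\mathfrak m_a^k$, where $k=\lceil m/\epsilon\rceil$. If $\sigma\circ h\not\equiv0$, then $kN_h(r,a)\le mT_{h,A}(r)+O(1)$.
\end{proof}

Let $V$ be smooth and $h:\Delta(R)\to V$. The Nevanlinna current of $h$ is the positive current
\[\Phi(\eta)=\Big[\int_0^r\frac{dt}t\int_{|z|<t}h^*\eta\Big].\]
Its value on a curvature form of $L$ is $\hh L$. It is closed when $c=0$, by the next lemma.

\begin{lemma}\label{cur}
For every smooth $1$-form $\eta$, we have $|\Phi(d\eta)|\le C\sqrt{c\hh A}\,\sup|\eta|$.
\end{lemma}

\begin{proof}
Let $\ell(t)$ be the length of $h(\{|z|=t\})$ and $a(t)$ the area of $h(\Delta(t))$. Write $T_h=T_{h,A}$. We have $\ell(t)^2\le Cta'(t)$. Apply the Cauchy--Schwarz inequality, with the weight $1-t$ if $R=1$. We get
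\[\int_0^r\ell(t)\frac{dt}t\le C\sqrt{s\,\big(T_h+dT_h/ds\big)}+O(1).\]
Put $U=T+T_h$. For $\epsilon>0$, the subset of $[s_n,2s_n]$ where $s\,dU/ds>\epsilon U^2$ has measure at most $2s_n/(\epsilon U(s_n))=o(s_n)$. So $s(dT_h/ds)/T^2$ tends to $0$ along the ultrafilter. The lemma follows from Stokes' formula and $[s]\le2c$.
\end{proof}

\section{Holomorphic mappings into foliated surfaces}

For entire curves, the inequalities of this section go back to McQuillan \cite{McQ} and Brunella \cite{Br1}, and to El Goul \cite{EG} in the logarithmic case. We need them on discs, with a counting function and with uniform constants, so we give proofs. We refer to \cite{Br2} for the basic facts on foliations.

Let $\F$ be a foliation with reduced singularities on a smooth projective surface $S$. Its canonical and normal bundles satisfy $K_S=K_\F-N_\F$. Each singular point is either a saddle-node, or a non-degenerate point with exactly two separatrices, which are smooth and transverse. Invariant curves have normal crossings.

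\begin{proposition}\label{surf}
Let $\Gamma$ be a reduced invariant curve, and let $B$ be a smooth curve everywhere transverse to $\F$. Let $\epsilon>0$. For a general map $h:\Delta(R)\to S$ tangent to $\F$,
\begin{align}
\hh{N_\F-\Gamma}&\ge-\epsilon\hh A-Cc,\label{normal}\\
\hh{K_\F+B}&\le[N^{(1)}_h(r,B)]+\epsilon\hh A+Cc.\label{taut}
\end{align}
\end{proposition}

\noindent{\bf A. Proof of (\ref{normal})}.
By Jouanolou's theorem \cite{Jo}, either $\F$ has finitely many invariant curves or it is a fibration. So only finitely many irreducible invariant curves have negative self-intersection. Since $h$ is general, we may enlarge $\Gamma$ so that it contains them. Put $L=N_\F-\Gamma$. We claim that
\begin{equation}\label{closed}
L\cdot\Phi\ge0\quad\text{for every closed positive current $\Phi$ directed by $\F$.}
\end{equation}
This implies (\ref{normal}). Otherwise there would be a sequence of maps with $\hh L<-\epsilon\hh A$ and $c/\hh A\to0$. By Lemma \ref{cur}, a weak limit of their currents $\Phi/\hh A$ would be closed, and it would contradict (\ref{closed}).

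To prove (\ref{closed}), write the Siu decomposition $\Phi=\sum\nu_j\Gamma_j+\Phi_0$. The curves $\Gamma_j$ are invariant. The foliation is defined by a section of $\Omega^1_S(\log\Gamma)\otimes L$. If $\Gamma_j\subset\Gamma$, its residue is a non-zero section of $L$ on the normalization of $\Gamma_j$, so $L\cdot\Gamma_j\ge0$. If $\Gamma_j\not\subset\Gamma$, the same argument applied to $\Gamma+\Gamma_j$ gives $L\cdot\Gamma_j\ge\Gamma_j^2\ge0$.

By Siu's theorem, $\Phi_0$ has no mass on any germ of curve. So it is given by an invariant transverse measure without atoms. Such a current vanishes near a saddle-node (see \cite{Br1}). Indeed, the holonomy of the strong separatrix is tangent to the identity and non-trivial, so the measure vanishes on a small transversal. By the sectorial normal form \cite{MR}, all but finitely many local leaves meet this transversal.

The bundle $-L$ is a sheaf of meromorphic $1$-forms. Away from the singular points it carries Bott's flat connection along the leaves, given by $e\mapsto\beta\otimes e$ when $de=\beta\wedge e$. Extend it, by a partition of unity, to a smooth connection $\mathcal D^0$ on the regular part. The curvature of $\mathcal D^0$ vanishes on the leaves. Near a saddle-node we modify $\mathcal D^0$ arbitrarily to make it smooth.

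Near a non-degenerate singular point, choose coordinates in which the separatrices are the axes. Then $\F$ is defined by $\omega_0=a\,dx/x+b\,dy/y$ with $a,b$ units, and
\[d\omega_0=\beta_0\wedge\omega_0,\qquad\beta_0=\frac{b_x}b\,dx+\frac{a_y}a\,dy.\]
The form $\beta_0$ is holomorphic. The bundle $-L$ is generated by $g\omega_0$, where $g\in\{1,x,y,xy\}$ defines the separatrices not contained in $\Gamma$. In this frame Bott's connection is $\beta_0+dg/g$. For $\rho>0$, let $\mathcal D^\rho$ be the connection with form $\beta_0+\partial\log(|g|^2+\rho)$. We use $\psi\mathcal D^\rho+(1-\psi)\mathcal D^0$, where $\psi\ge0$ is a cut-off function equal to $1$ near the point.

We obtain a smooth connection on all of $S$. On the support of $\Phi_0$, the resulting representative of $c_1(L)$ restricts on the leaves to the sum, over the non-degenerate points, of
\[\psi\,dd^c\log(|g|^2+\rho)-\frac1{2\pi\sqrt{-1}}\,\frac{\rho}{|g|^2+\rho}\,d\psi\wedge\frac{dg}g .\]
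The first term is non-negative. On the support of $d\psi$, the form $dg/g$ is bounded along the leaves, because $\{g=0\}$ is invariant. As $\Phi_0$ has no mass on $\{g=0\}$, the integral of the second term tends to $0$ with $\rho$. Hence $L\cdot\Phi_0\ge0$. \qed

\medskip
\noindent{\bf B. Proof of (\ref{taut})}.
We may assume that $h$ is not constant. Regard $h'$ as a meromorphic section $\zeta$ of $h^*(-K_\F-B)$. We estimate the two terms in (\ref{jensen}). Away from the singular points, $-K_\F-B$ is a subbundle of $T_S(-\log B)$. There $\zeta$ has only simple poles, lying over $B$, and $\|\zeta\|\le C\|h'\|$.

Let $p$ be a singular point, and let $v$ be a vector field generating $\F$ near $p$. There is $M$ such that $|v|\ge\mathrm{dist}(\cdot,p)^M$ near $p$. So the poles of $\zeta$ over $p$ contribute at most $MN_h(r,p)$. The branches of $h$ through $p$ lie in the separatrices, so Lemma \ref{dir} makes this as small a multiple of $\hh A$ as we wish.

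It remains to estimate $\|\zeta\|$ near $p$. Since $p$ is reduced, there is a formal coordinate $\hat y$ such that $v(\hat y)/\hat y$ is a unit. Given $k\ge2$, choose local coordinates $x,y$ that are rational functions, with $y\equiv\hat y$ modulo $\mathfrak m_p^k$. Then $v(y)=uy+O(|x|^k)$ with $u$ a unit. In the region $|y|\ge C_k|x|^k$, we get
\[\|\zeta\|\le C\,|(y\circ h)'/(y\circ h)|.\]
The ideal $(y,x^k)\subset\OO_{S,p}$ has colength $k$. So it contains a non-zero section $\sigma$ of $mA$ with $m=O(\sqrt k)$. In the region $|y|\le C_k|x|^k$, we have $\|\sigma\|\le C\,\mathrm{dist}(\cdot,p)^k$, and hence
\[\log^+\|\zeta\|\le\log^+\|h'\|+\frac Mk\log^+\frac1{\|\sigma\circ h\|}+O(1).\]
By Lemma \ref{ldl} and the First Main Theorem, the contribution of $p$ to $[m(r,\|\zeta\|)]$ is at most $Cc+(Mm/k)\hh A$. We conclude by taking $k$ large. \qed

\medskip
\noindent{\bf C. Equations of order one}.
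Let $X_1$ be the bundle of lines in $T_{\PP^2}(-\log D)$. Let $f_{[1]}:\Delta(R)\to X_1$ be the lift of $f$ given by its derivative.

\begin{theorem}\label{web}
Let $S_0\subsetneq X_1$ be an algebraic subset, and let $\epsilon>0$. If $f$ is general and the image of $f_{[1]}$ lies in $S_0$, then $\bar n\ge\kappa-\epsilon-Cc$.
\end{theorem}

\begin{proof}
We may assume that $S_0$ is an irreducible surface dominating $\PP^2$. Its points are tangent directions, so it carries a tautological foliation, and $f_{[1]}$ is tangent to it. By Seidenberg's theorem, there is a smooth model $\pi:S\to\PP^2$ of $S_0$ on which this foliation $\F$ is reduced.

Write $\pi^{-1}(D)=B\cup\Gamma$, where $\Gamma$ is the union of the invariant components. Further blow-ups keep $\F$ reduced and create only invariant curves. After finitely many of them, $B$ is smooth and everywhere transverse to $\F$. By the logarithmic ramification formula,
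\[(K_\F+B)-(N_\F-\Gamma)-\pi^*\OO(\kappa)=K_S+B+\Gamma-\pi^*(K_{\PP^2}+D)\]
is effective. For general $f$, the lift $h$ of $f$ to $S$ has $\hh A$ bounded by a constant, and $[N^{(1)}_h(r,B)]\le\bar n$. Now apply Proposition \ref{surf}.
\end{proof}

\section{Holomorphic mappings tangent to Riccati foliations}\label{secric}

Let $X$ be a smooth projective surface, and let $\pi:W\to X$ be the projectivization of a vector bundle of rank two. A \emph{Riccati foliation} is a codimension one foliation $\G$ on $W$ transverse to the general fiber. Equivalently, it is the projectivization of a flat meromorphic connection.

\begin{theorem}\label{ric}
Let $\G$ be a Riccati foliation, defined by a non-zero section $\omega$ of $\Omega^1_W\otimes\N$ for some line bundle $\N$. Let $A$ be ample on $W$, let $H$ be ample on $X$, and let $\epsilon>0$. Then a general map $h:\Delta(R)\to W$ with $h^*\omega=0$ satisfies
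\[\hh\N\ge-\epsilon\hh A-Cc\qquad\text{or}\qquad\hh{\pi^*H}\le Cc.\]
\end{theorem}

A \emph{polydisc Shimura orbifold} is a quotient $\mathfrak H=\Delta(1)^n/\Lambda$, where $\Lambda$ is an arithmetic unitary group in two variables over a CM field (see \cite[\S9]{CS}). Each complex embedding of the field gives a \emph{tautological} representation $\Lambda\to PGL_2(\C)$. These representations are Galois conjugate to one another, and $\Lambda$ acts on each factor $\Delta(1)$ through one of them. We recall the following result.

\begin{theorem}[Loray--Pereira--Touzet {\cite[Theorem E]{LPT}}]\label{lpt}
At least one of the following holds.

(i) $\G$ is the pull-back of a foliation on a surface by a dominant rational map.

(ii) There is a generically finite Galois map $W'\to W$ such that the pull-back of $\G$ is defined by a closed rational $1$-form.

(iii) The connection has regular singularities. Over a Zariski open set $U\subset X$, its projective monodromy is induced by a tautological representation, through a morphism $\phi:U\to\mathfrak H$ to a polydisc Shimura orbifold.
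\end{theorem}

We prove Theorem \ref{ric} in each of the three cases.

\medskip
\noindent{\bf A. Pull-backs from a surface}.
Let $\G$ be the pull-back of $\F$ by $W\dashrightarrow S$. We blow up $S$ so that it is smooth, the strict transform of the graph is flat over $S$, and $\F$ is reduced. Let $W_1$ be the normalization of this strict transform. We get a birational morphism $\mu:W_1\to W$, and a morphism $\psi:W_1\to S$ that maps no divisor to a point. Let $\omega_\F\in H^0(\Omega^1_S\otimes N_\F)$ define $\F$.

Let $E$ be a prime divisor of $W_1$. If $\psi(E)$ is $S$ or a non-invariant curve, then $\psi^*\omega_\F$ has non-zero restriction to $E$, so it does not vanish along $E$. Suppose that $\psi(E)$ is an invariant curve. Near a general point it is $\{y=0\}$, with $\omega_\F=dy$. If $y\circ\psi$ vanishes to order $e$ along $E$, then $\psi^*\omega_\F$ vanishes to order $e-1$.

So the zero divisor of $\psi^*\omega_\F$ is at most $\psi^*\Gamma$, for some reduced invariant curve $\Gamma$. The form $\mu^*\omega$ is regular and proportional to $\psi^*\omega_\F$. Since $W_1$ is normal, it follows that $\mu^*\N-\psi^*(N_\F-\Gamma)$ is effective. The first alternative of Theorem \ref{ric} now follows from (\ref{normal}).

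\medskip
\noindent{\bf B. Closed forms}.
Let $\theta$ be the closed form on $W'$, and let $M$ be the Galois group. If $\G$ has a rational first integral, we take $W'=W$, and for $\theta$ the differential of this integral. Otherwise there is no first integral on $W'$ either. For $\sigma\in M$, the ratio $\sigma^*\theta/\theta$ is constant on the leaves, so it is a constant $\chi(\sigma)$. After dividing by $\ker\chi$, we may assume that $\chi$ is injective.

\begin{lemma}\label{group}
There are a connected commutative algebraic group $G$ with an action of $M$, an equivariant rational map $\alpha:W'\dashrightarrow G$, and a translation invariant form $\theta_G$ with $\alpha^*\theta_G=\theta$, such that:

(a) an irreducible subvariety of $G$ on which $\theta_G$ vanishes is a point;

(b) every $\sigma\ne1$ in $M$ has finitely many fixed points in $G$;

(c) if $\gamma$ maps a punctured disc to $G$, is meromorphic at $0$, and $\gamma^*\theta_G$ has no pole at $0$, then $\gamma$ extends holomorphically with values in $G$.
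\end{lemma}

\begin{proof}
The first step is classical (cf. \cite{FW}). Let $U'\subset W'$ be a smooth affine open set on which $\theta$ is regular. Its quasi-Albanese map induces an isomorphism on $H^1$. Since $U'$ is affine, this map lifts to the universal vector extension, whose invariant forms represent all the classes in $H^1$. So $\theta$ is the pull-back of an invariant form plus the differential of a regular function. Adding a factor $\mathbb G_a$, we get $\alpha_0:W'\dashrightarrow G_0$ with $\theta=\alpha_0^*\theta_0$.

Now take the product $G_0^M$, on which $M$ permutes the factors, with the map $(\alpha_0\circ\sigma)_{\sigma\in M}$ and the form $|M|^{-1}\sum\chi(\sigma)^{-1}\mathrm{pr}_\sigma^*\theta_0$. Let $G$ be its quotient by the largest connected algebraic subgroup on which this form vanishes. Then $\sigma^*\theta_G=\chi(\sigma)\theta_G$, and $\theta_G$ vanishes on no algebraic subgroup of positive dimension.

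If $\theta_G$ vanishes on an irreducible subvariety, it vanishes on the subgroup generated by the differences of its points. This gives (a). It also vanishes on the fixed subgroup of $\sigma\neq1$, since $\chi(\sigma)\ne1$. This gives (b).

Finally, $G$ is an extension of an abelian variety by $\mathbb G_m^i\times\mathbb G_a^j$. By (a), $j\le1$ and $\theta_G$ is non-zero on the additive factor. We can write $\gamma(t)$ as the product of a holomorphic germ, a cocharacter $\nu(t)$, and an element $u\in t^{-1}\C[t^{-1}]$ of the additive factor. The polar part of $\gamma^*\theta_G$ is the sum of $\nu^*\theta_G$, which is a multiple of $dt/t$, and a non-zero multiple of $du$. If it vanishes, then $u=0$, and $\nu$ is trivial by (a). This gives (c).
\end{proof}

We choose a smooth model $W'$ on which $\alpha$ is a morphism to a projective compactification of $G$. Let $V$ be its image, and let $E$ be the zero divisor of $\theta$. The pull-back of $\omega$ is regular and proportional to $\theta$, so the pull-back of $\N$ plus $E$ is effective. It therefore suffices to show that
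\begin{equation}\label{zero}
\hh E\le\epsilon\hh A+Cc.
\end{equation}
The argument is modelled on the corresponding estimates for semi-abelian varieties \cite{NWY}.

By (c), applied to transverse discs, a general point of $E$ is mapped into $G$. By (a), each component of $E$ is mapped to a point. Let $\mathcal P\subset G$ be the finite set consisting of these points and of the fixed points in (b).

A general $h$ lifts to $\tilde h:Y\to W'$, where $Y\to\Delta(R)$ is a Galois covering whose group is a subgroup of $M$. Put $g=\alpha\circ\tilde h$. Then $g^*\theta_G=0$, so $g$ has values in $G$ by (c). If $g$ is constant, its value is not in $\mathcal P$ for general $h$. Then $\tilde h$ stays in a compact set disjoint from $E$, and $\hh E=0$. So we assume that $g$ is not constant.

Near $a\in\mathcal P\cap V$, write $\theta_G=d\varphi$ with $\varphi(a)=0$. The branches of $g$ through $a$ lie in $V\cap\{\varphi=0\}$. This germ has dimension less than $\dim V$, because $\theta\ne0$. By Lemma \ref{dir}, for any given $\epsilon'>0$ and general $h$,
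\begin{equation}\label{count}
\sum_{a\in\mathcal P}[N_g(r,a)]\le\epsilon'\hh A .
\end{equation}
A ramification point of $Y\to\Delta(R)$ is fixed by some $\sigma\ne1$, so $g$ maps it into $\mathcal P$. Hence the ramification counting function of $Y$ satisfies $[N_{\rm ram}]\le|M|\epsilon'\hh A$.

The image of $g$ does not lie in a coset of the additive factor, since $g^*\theta_G=0$. So there is an invariant form $\eta$ on the semi-abelian quotient of $G$ such that $\zeta=g^*\eta/dz\not\equiv0$. The function $\zeta$ has poles only on the ramification divisor, and $\eta$ is a logarithmic form. By the First Main Theorem and Lemma \ref{ldl}(b),
\[[m(r,1/\zeta)]\le[T_\zeta]\le|M|\epsilon'\hh A+Cc.\]
Let $u_i$ be rational functions on $G$ forming local coordinates centered at $a\in\mathcal P$. Where $g$ is close to $a$, we have
\[|\zeta|\le C\,\mathrm{dist}(g,a)\sum_i\Big|\frac{(u_i\circ g)'}{u_i\circ g}\Big|,\]
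the sum being over the $i$ with $u_i\circ g\not\equiv0$. By Lemma \ref{ldl}(a),
\begin{equation}\label{prox}
[m_g(r,a)]\le|M|\epsilon'\hh A+Cc.
\end{equation}
If a component $E_0$ of $E$ is mapped to $a$, then $\hh{E_0}\le[m_g(r,a)]+[N_g(r,a)]$. So (\ref{count}) and (\ref{prox}) give (\ref{zero}) when $\epsilon'$ is small.

\medskip
\noindent{\bf C. Shimura orbifolds}.
Suppose first that $\phi$ is not generically finite. Then it contracts the members of a pencil of curves. On a general member the connection has regular singularities and finite projective monodromy, so the horizontal lifts of this curve to $W$ are algebraic. These lifts are the general fibers of a rational map from $W$ to a surface. They are tangent to $\G$, so $\G$ descends to that surface, and we are in case (i).

Now let $\phi$ be generically finite. For general $h$, the set $\Omega=(\pi\circ h)^{-1}(U)$ has discrete complement in $\Delta(R)$. The map $\phi\circ\pi\circ h$ lifts to an equivariant map $(\tau_1,\dots,\tau_n)$ from the universal covering of $\Omega$ to $\Delta(1)^n$. Since $h$ is a horizontal section, the monodromy of $\pi_1(\Omega)$ fixes a point of $\PP^1$. By Galois conjugation, the same holds for every tautological representation. By reflection in the unit circle, the action on the $j$-th factor fixes a point $b_j$ with $|b_j|\le1$. Put
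\[\varphi_j=\log\frac{|1-\bar b_j\tau_j|^2}{1-|\tau_j|^2},\qquad\vartheta_j=dd^c\varphi_j=-dd^c\log(1-|\tau_j|^2).\]
The monodromy changes $\varphi_j$ by additive constants, so $d^c\varphi_j$ is well defined on $\Omega$. A direct computation gives
\[d\varphi_j\wedge d^c\varphi_j=\Big|\frac{\tau_j-b_j}{1-\bar b_j\tau_j}\Big|^2\vartheta_j\le\vartheta_j.\]
Let $\psi$ be a real function with compact support in $\Omega$. Stokes' formula gives $\int\psi^2\vartheta_j=-2\int\psi\,d\psi\wedge d^c\varphi_j$. By the Cauchy--Schwarz inequality,
\[\int\psi^2\vartheta_j\le4\int d\psi\wedge d^c\psi.\]
Points have zero capacity, so this extends to all $\psi$ with compact support in $\Delta(R)$. If $R=\infty$, we get $\vartheta_j=0$. If $R=1$, we let $\psi$ approximate $\min(1,\log|z|/\log t)$ and get $\int_{|z|<t}\vartheta_j\le2/(1-t)$. In both cases
\begin{equation}\label{area}
\Big[\int_{1/2}^r\frac{dt}t\int_{|z|<t}\vartheta_j\Big]\le Cc.
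\end{equation}

By the theorem of Baily--Borel \cite{BB}, there are cusp forms $\sigma_0,\dots,\sigma_l$ of some weight $(2k,\dots,2k)$ that define an algebraic embedding of the variety underlying $\mathfrak H$ in $\PP^l$. Their Petersson norms are bounded. Composing with $\phi$, we get a rational map $\iota:X\dashrightarrow\PP^l$ that is generically finite onto its image. Put $g=\iota\circ\pi\circ h$, and let $u$ be the pull-back of $\log\sum\|\sigma_i\|^2$ to $\Omega$. Then
\[dd^cu=g^*\omega_{FS}-2k\sum_j\vartheta_j\quad\text{on }\Omega.\]
The function $u$ is bounded above, and each $\vartheta_j$ has locally finite mass in $\Delta(R)$. So $u$ plus a local potential of $2k\sum\vartheta_j$ extends as a subharmonic function, and the relation holds on $\Delta(R)$ with $\ge$ in place of $=$. The Green--Jensen formula and (\ref{area}) give $[T_g]\le Cc$. Since $\iota$ is generically finite, $\hh{\pi^*H}\le Cc$ for general $h$. This completes the proof of Theorem \ref{ric}. \qed

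\section{Holomorphic mappings into $\PP^2$}

\noindent{\bf A. Jet differentials}.
Write $\Omega_D=\Omega^1_{\PP^2}(\log D)$. Let $H$ be the hyperplane class, and let $\xi=\OO_{X_1}(1)$. Since $D$ is smooth, $T_{\PP^2}(-\log D)$ is the kernel of $\nabla F:\OO(1)^3\to\OO(d)$. So, as in \cite[\S3]{CCRT},
\[X_1=\{(x,v)\in\PP^2\times\PP^2~|~\nabla F(x)\cdot v=0\},\qquad\xi=\OO(-1,1).\]
If $x(z)$ is a local lift of $f$ to $\C^3$, then $f_{[1]}=(x,v)$ with
\begin{equation}\label{v}
v=x'-\frac1d\,\frac{(F\circ x)'}{F\circ x}\,x .
\end{equation}
It follows that $\xi^3=-3\kappa-3$, $\xi^2H=\kappa$ and $\xi H^2=1$. Line bundles on $\PP^2\times\PP^2$ have no $H^1$. So every section of $S^b\Omega_D(e)$ is given by a polynomial of bidegree $(e-b,b)$ in $(x,v)$. In particular
\begin{equation}\label{vanish}
H^0(\PP^2,S^b\Omega_D(e))=0\quad\text{for }e<b.
\end{equation}

We recall the invariant logarithmic jet differentials of order two \cite{De,DL}. For a local basis $\eta_1,\eta_2$ of $\Omega_D$, write $f^*\eta_i=a_i\,dz$ and $w=a_1a_2'-a_1'a_2$. Give $a_1,a_2,w$ the weights $1,1,3$. The bundle $E_m$ consists of the polynomials in $a_1,a_2,w$ of weight $m$. A change of basis multiplies $w$ by the determinant and adds a cubic form in $a_1,a_2$. So the degree in $w$ defines a filtration of $E_m$, with graded pieces
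\begin{equation}\label{graded}
S^{m-3j}\Omega_D(j\kappa),\qquad0\le j\le m/3.
\end{equation}

The algebra $\bigoplus E_m$ is locally a polynomial ring. Hence a non-zero section of $E_m(-t)$ is a product of \emph{prime} sections, meaning sections of bundles $E_{m_0}(-t_0)$ whose zero divisor in the relative spectrum of this algebra is reduced and irreducible. If $Q_0$ is prime, we put
\[\mathcal Q_m=E_m/Q_0E_{m-m_0}(t_0).\]
When $Q_0(f)\equiv0$, the sections of $\mathcal Q_m(-t)$ can be evaluated on $f$.

\begin{lemma}\label{jet}
Assume that the image of $f$ is not in $D$. Then $\hh\xi\le\bar n+Cc$ for the map $f_{[1]}$. Moreover, let $Q$ be a section of $E_m(-t)$, or a section of $\mathcal Q_m(-t)$ where $Q_0(f)\equiv0$. If $Q(f)\not\equiv0$, then $t\le m\bar n+Cc$.
\end{lemma}

\begin{proof}
The derivative $f'$ is a meromorphic section of $f_{[1]}^*(-\xi)$, with simple poles on $f^{-1}(D)$. Similarly, $Q(f)$ is a meromorphic section of $f^*\OO(-t)$, with poles of order at most $m$ on $f^{-1}(D)$. On each set of a finite covering we can take $\eta_i=du_i/u_i$ with $u_i$ rational, and represent $Q$ by a polynomial with bounded coefficients. Both statements follow from (\ref{jensen}) and Lemma \ref{ldl}.
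\end{proof}

\noindent{\bf B. Two differential equations}.
The next two lemmas are quantitative forms of arguments of Demailly and El Goul \cite{DE,EG}.

\begin{lemma}\label{rr}
(a) There is a non-zero section of some $E_m(-t)$ with $m>0$ and $t\ge\delta m$.

(b) Let $Q_0\in H^0(E_{m_0}(-t_0))$ be prime, of positive degree in $w$, with $t_0/m_0\le(\kappa-1)/4$. Then there is a non-zero section of some $\mathcal Q_m(-t)$ with $m>0$ and $t\ge\delta m$.
\end{lemma}

\begin{proof}
By Serre duality, $H^2(S^b\Omega_D(j\kappa-t))$ is dual to $H^0(S^b\Omega_D(t-3-(b+j)\kappa))$. By (\ref{vanish}) and (\ref{graded}), $H^2(E_m(-t))=0$ for $t\le m\kappa/3$. The same then holds for the quotient $\mathcal Q_m(-t)$. As $\delta<\kappa/3$, it suffices to find positive Euler characteristics.

The function $\chi(S^b\Omega_D(e))$ is a polynomial in $(b,e)$ with leading part
\[\tfrac16(b\xi+eH)^3=\tfrac16\big(-(3\kappa+3)b^3+3\kappa b^2e+3be^2\big).\]
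We sum over the pieces (\ref{graded}). For $m$ divisible by $3$, we find that $\chi(E_m(-t))$ is a polynomial in $(m,t)$ with leading part $\Psi(m,t)/648$, where
\[\Psi(m,t)=(4\kappa^2-27\kappa-27)m^4-48\kappa m^3t+54m^2t^2.\]
Since $\kappa=30\delta+26$, we have $\Psi(1,\delta)=2214\delta^2+4182\delta+1975>0$. This proves (a).

For (b), note that $\Psi_t(1,\delta)=108\delta-48\kappa<0$. So at the point $(1,\delta)$,
\[\Psi_m+\frac{t_0}{m_0}\Psi_t\ \ge\ \Psi_m+\frac{\kappa-1}4\Psi_t=198\delta^2+291\delta+100>0.\]
The left side is still positive at $(1,\delta')$ for some rational $\delta'$ slightly larger than $\delta$. Let $m$ be large and divisible, and put $t=\delta'm$. Then
\begin{align*}
\sum_{i=0}^2\chi\big(\mathcal Q_{m-im_0}(it_0-t)\big)&=\chi(E_m(-t))-\chi\big(E_{m-3m_0}(3t_0-t)\big)\\
&=\frac{3m^3}{648}\,(m_0\Psi_m+t_0\Psi_t)(1,\delta')+O(m^2)
\end{align*}
is positive. So one of the three sheaves has a non-zero section, and $(t-it_0)/(m-im_0)\ge\delta$ for large $m$.
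\end{proof}

\begin{lemma}\label{slope}
Let $Q_0\in H^0(E_{m_0}(-t_0))$ be prime, of degree $k\ge1$ in $w$. If $t_0/m_0>(\kappa-1)/4$, then $k=1$, $m_0=3$, and $p:=\kappa-t_0$ satisfies $0\le p<d/4$.
\end{lemma}

\begin{proof}
Write $m_0=3k+b$. Suppose that $k\ge2$. The discriminant of $Q_0$ with respect to $w$ is a section of
\[S^{(k-1)(3k+2b)}\Omega_D\big((k-1)(k\kappa-2t_0)\big).\]
It is non-zero because $Q_0$ is prime. By (\ref{vanish}), $2t_0\le k(\kappa-3)-2b$. Hence $t_0/m_0\le(\kappa-3)/6$, contrary to the assumption.

So $k=1$. The coefficient of $w$ is a non-zero section of $S^b\Omega_D(\kappa-t_0)$, and (\ref{vanish}) gives $t_0\le\kappa-b$. If $b\ge1$, then $t_0/m_0\le(\kappa-1)/4$. Therefore $b=0$, and $3(\kappa-1)/4<t_0\le\kappa$.
\end{proof}

\noindent{\bf C. The flat connection}.
We now study the case left open by Lemma \ref{rr}(b). The coefficient of $w$ in $Q_0$ is then a homogeneous polynomial $P(x)$ of degree $p<d/4$.

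\begin{proposition}\label{flat}
Let $Q_0$ be as in the conclusion of Lemma \ref{slope}. There is a Riccati foliation on $X_1$, defined by a section $\omega$ of $\Omega^1_{X_1}\otimes(2\xi-t_0H)$, with the following property. If $Q_0(f)\equiv0$ and the image of $f$ is not contained in $\{PF=0\}$, then $f_{[1]}^*\omega=0$.
\end{proposition}

\begin{proof}
We use two consequences of the smoothness of $D$.

($*$) The partial derivatives of $F$ form a regular sequence. So they satisfy no non-trivial linear relation with coefficients of degree less than $d-1$.

($**$) The ideal $I=(F,\nabla F\cdot v)\subset\C[x,v]$ is prime. Indeed, it is a complete intersection of dimension $4$, and it is smooth and irreducible outside the $3$-dimensional set $\{x=0\}$.

\smallskip
\emph{Step 1: the equation has low degree, and $D$ is a solution.}
The Wronskian $\mathcal W=\det(x,x',x'')$ is a section of $E_3(3)$. Its coefficient of $w$ has divisor $D$, so we may take this coefficient to be $F$. Then $FQ_0-P\mathcal W$ is a section of $S^3\Omega_D(p+3)$. Thus
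\begin{equation}\label{eq}
FQ_0=P\mathcal W+\Xi(x,v),
\end{equation}
where $\Xi$ is a polynomial of bidegree $(p,3)$.

Take local coordinates $(y_1,y_2)$ with $D=\{y_1=0\}$, and let $a_1=y_1'/y_1$, $a_2=y_2'$. Then $y_1'=y_1a_1$ and $y_1''=y_1(a_1'+a_1^2)$. So over $D$ the value of $\mathcal W$ is its value on a jet of $D$, and it depends only on $a_2$. By (\ref{eq}), the same is true of $\Xi$. By (\ref{v}), changing $a_1$ over $D$ amounts to adding to $v$ a multiple of $x$. Hence $\sum x_i\,\partial\Xi/\partial v_i$ lies in $I$. Its degree in $x$ is $p+1<d-1$, so it is zero.

Thus $\Xi(x,v+\lambda x)=\Xi(x,v)$ identically. In particular $\Xi$ vanishes when $x\wedge v=0$, so it lies in the prime ideal generated by the components of $x\wedge v$. We write
\[\Xi(x,v)=\det(x,v,B_x(v,v)),\]
where $B_x$ is a symmetric bilinear map with values in $\C^3$ and coefficients of degree $p-1$ in $x$. Now (\ref{eq}) reads
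\begin{equation}\label{geod}
FQ_0=\det\big(x,\,x',\,Px''+B_x(x',x')\big),
\end{equation}
and the right side vanishes on the jets of $D$.

\smallskip
\emph{Step 2: flatness.}
Along a local parametrization of $D$, the vector $x\wedge x'$ is a non-zero multiple of $\nabla F$, and $\nabla F\cdot x''=-\mathrm{Hess}F(x',x')$. By Step 1 and ($**$),
\[P\,\mathrm{Hess}F(v,v)-\nabla F\cdot B_x(v,v)=\alpha\,\nabla F\cdot v+\beta F,\]
where $\alpha$ and $\beta$ have bidegrees $(p-1,1)$ and $(p-2,2)$. We add $\alpha v+\beta x/d$ to $B_x(v,v)$. This does not change (\ref{geod}). By Euler's identity we then have, on all of $\C^3$,
\begin{equation}\label{hess}
P\,\mathrm{Hess}F(u,v)=\nabla F\cdot B_x(u,v).
\end{equation}
Consider the meromorphic connection
\[\mathcal Dv=dv+P^{-1}B_x(dx,v)\]
on the tangent bundle of $\C^3$. Equation (\ref{hess}) says that the differential of $F$ is parallel. So the curvature $\mathcal R$ of $\mathcal D$ satisfies $\nabla F\cdot\mathcal R=0$. The entries of $P^2\mathcal R$ are polynomials of degree $2p-2<d-1$. By ($*$), $\mathcal R=0$.

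Taking $u=x$ in (\ref{hess}) and using ($*$) again, we also get
\begin{equation}\label{euler}
B_x(x,v)=(d-1)Pv.
\end{equation}

\smallskip
\emph{Step 3: the foliation.}
On the variety $\{\nabla F(x)\cdot v=0,\ x\ne0,\ v\ne0\}$, both $v$ and $P\mathcal Dv$ are annihilated by $\nabla F$, which does not vanish. So there is a regular $1$-form $\omega$ such that
\[v\wedge\big(P\,dv+B_x(dx,v)\big)=\omega\,\nabla F.\]
It vanishes on the Euler field in $v$, and by (\ref{euler}) on the Euler field in $x$. It has bidegree $(p-d+1,2)$. So it descends to $X_1$, with values in
\[\OO(p-d+1,2)=2\xi+(p-\kappa)H=2\xi-t_0H.\]
Outside $\{P=0\}$, its kernel is the horizontal distribution of the flat connection induced by $\mathcal D$ on the lines of the parallel subbundle $\ker\nabla F$. Hence $\omega$ defines a Riccati foliation.

Finally, let $Q_0(f)\equiv0$. Near a general point of $\Delta(R)$, choose a lift $x(z)$ of $f$ with $F(x)=1$, so that $v=x'$. By (\ref{geod}), the vector $Px''+B_x(x',x')$ is a combination of $x$ and $x'$. By (\ref{hess}), it is annihilated by $\nabla F$. Since $\nabla F\cdot x'=0$ and $\nabla F\cdot x\ne0$, it is a multiple of $x'$. This means that $f_{[1]}^*\omega=0$.
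\end{proof}

\noindent{\bf D. The proof of Theorem \ref{main}}.
We must show that $\bar n\ge\delta-Cc$ for general $f$. Since $\kappa>\delta$, Theorem \ref{web} gives this whenever the image of $f_{[1]}$ lies in a proper algebraic subset of $X_1$ that depends only on $D$.

Fix a section $Q$ as in Lemma \ref{rr}(a). If $Q(f)\not\equiv0$, we are done by Lemma \ref{jet}. Otherwise $Q_0(f)\equiv0$ for one of the finitely many prime factors $Q_0\in H^0(E_{m_0}(-t_0))$ of $Q$. There are three cases.

\smallskip
\emph{Case 1: $Q_0$ does not involve $w$.} Then $Q_0$ defines a proper algebraic subset of $X_1$ containing the image of $f_{[1]}$, and Theorem \ref{web} applies.

\smallskip
\emph{Case 2: $Q_0$ involves $w$, and $t_0/m_0\le(\kappa-1)/4$.} Fix a section $Q_1$ as in Lemma \ref{rr}(b). If $Q_1(f)\not\equiv0$, we are done by Lemma \ref{jet}. Suppose that $Q_1(f)\equiv0$. The sheaves $\mathcal Q_m$ are torsion free, because $Q_0$ is prime and involves $w$. So on an affine open set, $Q_1$ is represented by a polynomial not divisible by $Q_0$. The resultant of these two polynomials with respect to $w$ is a non-zero form in $a_1,a_2$ that vanishes on $f$. Again Theorem \ref{web} applies.

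\smallskip
\emph{Case 3: $Q_0$ involves $w$, and $t_0/m_0>(\kappa-1)/4$.} By Lemma \ref{slope} and Proposition \ref{flat}, $f_{[1]}$ is tangent to a Riccati foliation with $\N=2\xi-t_0H$, where $t_0>3(\kappa-1)/4$. We apply Theorem \ref{ric} with $A=\xi+2H=\OO(1,1)$. Note that $\hh A\le d+2+Cc$, by Lemma \ref{jet}.

If the image of $f_{[1]}$ lies in the exceptional subset of Theorem \ref{ric}, then Theorem \ref{web} applies. If $1=\hh H\le Cc$, the desired inequality holds after enlarging $C$. Otherwise, by Lemma \ref{jet},
\[2\bar n\ge2\hh\xi-Cc\ge t_0-\epsilon(d+2)-Cc.\]
Since $t_0>2\delta$, a sufficiently small $\epsilon$ gives $\bar n\ge\delta-Cc$.

\smallskip
Only finitely many algebraic subsets of $\PP^2$ and finitely many constants have been used, and all of them depend only on $D$. We take for $Z$ a curve containing $D$ and these subsets. This proves Theorem \ref{main}. \qed

\end{document}
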